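\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{Thm}[theorem]{Theorem}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Lem}[theorem]{Lemma}
\newtheorem{Cor}[theorem]{Corollary}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\theoremstyle{definition}
\newtheorem{Def}[theorem]{Definition}
\newtheorem{Emp}[theorem]{}
\numberwithin{equation}{section}
\DeclareMathOperator{\fpt}{fpt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ac}{ac}
\newcommand{\cO}{\mathcal O}
\newcommand{\cV}{\mathcal V}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\FF}{\mathbb F}
\newcommand{\wF}{\widetilde F}
\newcommand{\lan}{\langle}
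\newcommand{\ran}{\rangle}

\title[Logarithmic forms and Igusa's zeta function]
{Logarithmic forms, and the first pole of Igusa's zeta function in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Igusa's zeta function of an arbitrary polynomial over $\FF_q((t))$ continues meromorphically across the line $\operatorname{Re}s=-c$, where $c$ is the $F$-pure threshold. For an $F$-pure complete intersection we deduce that the normalized number of points modulo $t^m$ is a quasi-polynomial in $m$, up to an exponentially small error. We also bound this number explicitly, with the optimal power of $m$, uniformly in $q$ and in the coefficients. There is no restriction on the characteristic or on the dimension, and resolution of singularities is not used. Our main tool is a formula expressing the Cartier operator as a product of logarithmic Jacobians.
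\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Motivation and statement of results}

\begin{Emp}
{\bf The case of characteristic zero.}
Let $F$ be a non-archimedean local field with ring of integers $\cO$, uniformizer $t$, valuation $v$ and residue field $\FF_q$ of characteristic $p$. For $y\in F^\times$ we set $|y|:=q^{-v(y)}$ and $\ac(y):=yt^{-v(y)}$. A non-zero polynomial $f\in F[x]=F[x_1,\ldots,x_n]$, a character $\chi$ of $\cO^\times$ and a locally constant compactly supported function $\phi$ on $F^n$ give rise to the zeta function
\[
Z(s):=\int_{F^n}\phi(x)\chi(\ac f(x))|f(x)|^s\,dx,\qquad \operatorname{Re}s>0,
\]
where $\vol(\cO^n)=1$. When $F$ has characteristic zero, Igusa deduced from Hironaka's theorem that $Z(s)$ is a rational function of $q^{-s}$, with poles of order at most $n$ (see \cite{Ig}). The poles govern the number of solutions of the congruences $f\equiv0\bmod t^m$, and those with the largest real part give the main term.
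\end{Emp}

\begin{Emp}\label{E:history}
{\bf The case of positive characteristic.}
From now on $F=\FF_q((t))$. It is a long-standing problem to extend Igusa's theorem to this case (compare \cite{De}). His argument applies whenever $f$ has an embedded resolution over $F$. Rationality was also proven by direct computation for semiquasihomogeneous and Newton non-degenerate polynomials \cite{Z1,Z2}, and for certain families in three variables \cite{YH}.

For a general $f$ one has to control the volumes of the sets $\{|f|\le\epsilon\}$ in some other way. Glazer and Hendel \cite{GH} showed that the integral converges for $\operatorname{Re}s>-c_0$, where $c_0>0$ is explicit in terms of $n$ and $\deg f$. Related volume estimates are studied in \cite{AGKS}, in connection with the integrability of characters. Estimates of this kind do not continue $Z(s)$ beyond its domain of convergence.

There are recent announcements about resolution itself. The report \cite{JS} sketches a proof in characteristic large with respect to the dimension, and mentions an anonymous Lean project treating all characteristics; see also the preprint \cite{Ti}. We have not verified these works and do not use them.
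\end{Emp}

\begin{Emp}\label{E:Fpure}
{\bf $F$-pure singularities.}
Let $k$ be a field of characteristic $p$. For $a\in k^n$ we denote by $\fm_a\subset k[x]$ the ideal of $a$, and by $\fm_a^{[p^e]}$ the ideal generated by the $(x_i-a_i)^{p^e}$.

(a) The {\em $F$-pure threshold} of $f\ne0$ at a zero $a$ is
\[
\fpt_a(f):=\lim_{e\to\infty}p^{-e}\max\{j\mid f^j\notin\fm_a^{[p^e]}\}\in(0,1]
\]
(see \cite{TW,MTW}). For $k=F$ these numbers are rational, and only finitely many of them occur for a given $f$ (see \ref{E:test}).

(b) We say that $f_1,\ldots,f_r\in k[x]$, $r\ge1$, form an {\em $F$-pure complete intersection} at a common zero $a$, if their zero scheme has codimension $r$ at $a$ and $(f_1\cdots f_r)^{p-1}\notin\fm_a^{[p]}$. By Fedder's criterion \cite{Fe}, this means that the local ring at $a$ is an $F$-pure complete intersection in the usual sense. The condition is unchanged by extension of $k$.

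(c) For $f_1,\ldots,f_r\in\cO[x]$, let $N_m$ be the number of their common zeros in $(\cO/t^m)^n$.
\end{Emp}

Our main results are the following.

\begin{Main}\label{T:A}
(a) Assume that $f\ne0$ vanishes somewhere on the support of $\phi$, and let $c$ be the minimum of $\fpt_a(f)$ over the zeros $a$ lying in this support. Then there exist an integer $M\ge1$ and $\delta>0$ such that
\[
(1-q^{-M(s+c)})^nZ(s)
\]
extends holomorphically to the half-plane $\operatorname{Re}s>-c-\delta$.

(b) The same conclusion holds for every rational $c>0$, if $dx$ is replaced by $|g|\,dx$, where $g$ lies in the test ideal $\tau(f^{c-\epsilon})$ for all small $\epsilon>0$.
\end{Main}

\begin{Main}\label{T:B}
Assume that $f_1,\ldots,f_r\in\cO[x]$ form an $F$-pure complete intersection over $F$ at each of their common zeros in $\cO^n$. Then there exist a quasi-polynomial $Q$ of degree at most $n-r$ and $\delta>0$ such that
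\[
N_m=q^{m(n-r)}\bigl(Q(m)+O(q^{-\delta m})\bigr).
\]
\end{Main}

\begin{Main}\label{T:C}
Let $f_1,\ldots,f_r\in\cO[x]$ have degree at most $d$, where $d\ge1$. Assume that their reductions modulo $t$ form an $F$-pure complete intersection at each of their common zeros in $\FF_q^n$. Then for every $m\ge1$ we have
\[
N_m\le(2n^2pd)^{5n}\,m^{n-r}\,q^{m(n-r)}.
\]
\end{Main}

\begin{Emp}
{\bf Remarks.}
(a) Suppose that the Jacobian matrix in Theorem \ref{T:B} has rank $r$ over $F$ at some common zero in $\cO^n$. Then $N_mq^{-m(n-r)}$ is bounded below by a positive constant, so $Q$ is a true main term. In particular, for such a hypersurface, $\chi=1$ and $\phi=1_{\cO^n}$, the point $s=-1$ is the first pole of $Z(s)$, and Theorem \ref{T:A} continues $Z(s)$ beyond it.

(b) The exponent $n$ in Theorem \ref{T:A} is attained by $x_1\cdots x_n$. The exponent $n-r$ in Theorems \ref{T:B} and \ref{T:C} is attained by $(x_1,\ldots,x_{r-1},x_r\cdots x_n)$.

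(c) A hypersurface whose leading monomial for some monomial order is squarefree is $F$-pure everywhere (compare \cite{Kn}). This includes every non-zero polynomial of degree at most one in each variable, such as permanents and graph polynomials. The singular loci in this class are arbitrarily complicated. Indeed, after adding variables, every affine scheme of finite type is defined by equations $g_i$ of degree at most one in each variable. The singular scheme of $\sum_iy_ig_i$ then meets $\{y=0\}$ in the given scheme.

(d) We do not prove that $Z(s)$ is rational. Moreover, the $F$-pure threshold can be smaller than the log canonical threshold, and then Theorem \ref{T:A}(a) need not reach the first pole. An embedded resolution over $F$ would give rationality. Its mere existence would not give an explicit bound as in Theorem \ref{T:C}.
\end{Emp}

\subsection{The method}

\begin{Emp}
{\bf Domination by logarithmic forms.}
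A resolution shows that a log canonical volume form is locally bounded by a form $d\log u_1\wedge\ldots\wedge d\log u_n$, where the $u_i$ are coordinates. We keep the bound, but we no longer ask the $u_i$ to be coordinates. This weaker property can be read off from the Cartier operator. Namely, for every rational function $g\neq0$, the quotient
\[
\partial_1^{p-1}\cdots\partial_n^{p-1}(g)/g
\]
is either zero or a product of $p-1$ logarithmic Jacobians (Proposition \ref{P:product}). It follows that the measure $|f|^{-c}dx$ is bounded by finitely many logarithmic forms (Theorem \ref{T:dom}).

Triangular systems of logarithmic differentials appear in Kato's study of forms fixed by the Cartier operator \cite{Ka}. Estimating a sublevel set by differentiating in one variable after another is a standard device in harmonic analysis (compare \cite{CCW}). Our formula combines these two ideas.
\end{Emp}

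\begin{Emp}
{\bf Integration over a covering of a torus.}
The map $u=(u_1,\ldots,u_n)$ turns our integral into the integral over a torus of a bounded function, given by summation over the fibers of $u$. This map can be wildly ramified at infinity. However, a random point $y$ of the torus and its derivative $dy/dt$ behave like independent variables. We deduce from this that the $F$-points above $y$ lie on tame sheets (Lemma \ref{L:tame}).

Here we use Kuhlmann's stability theorem \cite{Ku}, as is done in the uniformization of Abhyankar places \cite{KK}. Translations of the torus lift to tame sheets. This makes the integrals asymptotically periodic, which suffices for the continuation (Theorem \ref{T:int}).
\end{Emp}

\subsection{Plan of the paper}
Section 1 contains the product formula and its consequences for test ideals and complete intersections. Section 2 treats integrals of functions bounded by logarithmic forms; it makes no use of $F$-purity. The three theorems are deduced in Section 3.

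\section{Logarithmic forms and the Cartier operator}

\subsection{The product formula}

\begin{Emp}\label{E:not}
{\bf Notation.}
(a) We set $K:=F(x_1,\ldots,x_n)$, $\partial_i:=\partial/\partial x_i$ and $\nabla:=\partial_1^{p-1}\cdots\partial_n^{p-1}$. The letter $\gamma$ always denotes an element of $\{0,\ldots,p-1\}^n$, and $\gamma^*:=(p-1,\ldots,p-1)-\gamma$.

(b) For $u=(u_1,\ldots,u_n)\in(K^\times)^n$ we set $J_u:=\det(u_i^{-1}\partial_ju_i)$. Thus
\[
d\log u_1\wedge\ldots\wedge d\log u_n=J_u\,dx_1\wedge\ldots\wedge dx_n.
\]
If $J_u\ne0$, then $K$ is a finite separable extension of the rational function field $F(u)$.

(c) Hypersurfaces in $F^n$ have measure zero (see Lemma \ref{L:remez}). Subsets of $F^n$, and inequalities between functions on them, are considered up to a hypersurface.
\end{Emp}

\begin{Def}
(a) A subset of $F^n$ is {\em basic}, if it is given by finitely many inequalities $v(h(x))\ge0$ with $h\in K^\times$. For example, balls are basic. Strict inequalities are also allowed, since $v(h)>0$ means $v(h/t)\ge0$.

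(b) A non-negative function $\Theta$ on a set $S\subset F^n$ is {\em log-bounded}, if there exist a constant $C$ and finitely many $u\in(K^\times)^n$ such that $\Theta\le C\max_u|J_u|$ on $S$.
\end{Def}

\begin{Prop}\label{P:product}
Let $\xi_1,\ldots,\xi_s$ be commuting derivations of $K$ with $\xi_i^p=0$. For $g\in K$ set $g_0:=g$ and $g_i:=\xi_i^{p-1}g_{i-1}$, and assume that $g_s\ne0$. Then the elements $u_{i,k}:=\xi_i^kg_{i-1}$, $0\le k\le p-1$, are non-zero, and
\[
g_s=g\cdot\prod_{k=0}^{p-2}\det\bigl(u_{i,k}^{-1}\xi_ju_{i,k}\bigr)_{1\le i,j\le s}.
\]
In particular, if $\nabla g\ne0$, then $\nabla g=g\prod_{k=0}^{p-2}J_{u^{(k)}}$ for some $u^{(0)},\ldots,u^{(p-2)}\in(K^\times)^n$.
\end{Prop}

\begin{proof}
The element $g_s$ is an iterated derivative of each $u_{i,k}$, so $u_{i,k}\ne0$. For $j<i$ we have $\xi_ju_{i,k}=0$, because the derivations commute and $\xi_j^p=0$. Hence the $k$-th matrix is triangular, and its determinant is $\prod_iu_{i,k+1}/u_{i,k}$. The product of these determinants is $\prod_ig_i/g_{i-1}=g_s/g$.
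\end{proof}

\subsection{Application to test ideals}

\begin{Emp}\label{E:test}
{\bf Recollections.} We use the following facts from \cite{BMS1,BMS2}. Let $R:=F[x]$ and $0\ne f\in R$.

(a) For an ideal $\fa\subset R$, let $\fa^{[1/p^e]}$ be the smallest ideal whose $p^e$-th Frobenius power contains $\fa$. Every $g\in R$ has a unique expansion
\begin{equation}\label{Eq:exp}
g=\sum_{i=0}^{p-1}\sum_\gamma g_{i,\gamma}^p\,t^ix^\gamma,\qquad g_{i,\gamma}\in R.
\end{equation}
The ideal $\fa^{[1/p]}$ is generated by the $g_{i,\gamma}$, where $g$ runs over generators of $\fa$.

(b) The test ideal $\tau(f^c)$ equals $(f^{\lceil cp^e\rceil})^{[1/p^e]}$ for $e\gg0$. It decreases with $c$, and its jumps form a discrete set of rational numbers. Hence for $c>0$ the ideal $\tau_c:=\tau(f^{c-\epsilon})$ does not depend on the small number $\epsilon>0$. It contains a power of $f$, and the definition gives
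\begin{equation}\label{Eq:test}
\tau_{c+1}=f\tau_c,\qquad \tau_c=(\tau_{pc})^{[1/p]}.
\end{equation}

(c) For a zero $a\in F^n$ of $f$, we have $\tau(f^c)\subset\fm_a$ if and only if $c\ge\fpt_a(f)$. In particular, $\fpt_a(f)$ is a jump, and $\tau_c\not\subset\fm_a$ for $c\le\fpt_a(f)$.
\end{Emp}

\begin{Emp}
{\bf Notation.} Fix a bounded set $S\subset F^n$. For an ideal $\fa=(g_1,\ldots,g_l)$ we set $|\fa|(x):=\max_j|g_j(x)|$. Another choice of generators changes this function on $S$ by a factor lying between two positive constants.
\end{Emp}

\begin{Lem}\label{L:root}
For every ideal $\fa\subset R$ there exists a log-bounded function $\Lambda$ on $S$ such that $|\fa^{[1/p]}|^p\le|\fa|\cdot\Lambda^{p-1}$.
\end{Lem}

\begin{proof}
Let $g$ be a generator of $\fa$. It follows from \eqref{Eq:exp} that
\[
\nabla(x^{\gamma^*}g)=(-1)^n\sum_{i=0}^{p-1}g_{i,\gamma}^p\,t^i.
\]
At a point of $F^n$, the non-zero terms on the right have valuations which are distinct modulo $p$. Therefore $|g_{i,\gamma}|^p\le q^{p-1}|\nabla(x^{\gamma^*}g)|$. Now apply Proposition \ref{P:product} to $x^{\gamma^*}g$, and use that $x^{\gamma^*}$ is bounded on $S$.
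\end{proof}

\begin{Thm}\label{T:dom}
For every rational $c>0$, the function $\Theta_c:=|\tau_c|\cdot|f|^{-c}$ is log-bounded on $S$.
\end{Thm}

\begin{proof}
By the first equality of \eqref{Eq:test}, the function $\Theta_c$ depends only on the class of $c$ modulo $\ZZ$, up to bounded factors. By the second equality and Lemma \ref{L:root}, we have $\Theta_c^p\le\Theta_{pc}\Lambda_c^{p-1}$ with $\Lambda_c$ log-bounded.

Since $c$ is rational, there exists $e$ such that $p^{e+1}c$ is congruent modulo $\ZZ$ to one of $c,pc,\ldots,p^ec$. Thus $\Theta:=\max_{0\le j\le e}\Theta_{p^jc}$ satisfies $\Theta^p\le\Theta\Lambda^{p-1}$ for a log-bounded $\Lambda$. Hence $\Theta_c\le\Theta\le\Lambda$.
\end{proof}

\subsection{The relative version}

To obtain the optimal power of $m$, we need logarithmic forms which contain the equations among their entries.

\begin{Emp}\label{E:rel}
{\bf Set-up.} Let $f_1,\ldots,f_r\in\cO[x]$ have degree at most $d$, and set $D:=2n^2pd$.

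(a) Let $c_1,\ldots,c_r$ be independent variables. We define $H_\gamma\in\cO[x]$ by
\[
H_\gamma:=\nabla\Bigl(x^\gamma\prod_{i=1}^r(f_i-c_i)^{p-1}\Bigr)\Big|_{c_i=f_i},
\]
where the substitution is made after the differentiation.

(b) Let $k$ be $F$ or $\FF_q$, and assume that the images of the $f_i$ in $k[x]$ form an $F$-pure complete intersection at $a\in k^n$. We claim that $H_\gamma(a)\ne0$ in $k$ for some $\gamma$.

Indeed, the expansion of $h:=(f_1\cdots f_r)^{p-1}$ at $a$ contains some monomial $(x-a)^\gamma$, so $\nabla((x-a)^{\gamma^*}h)(a)\ne0$. Expanding $(x-a)^{\gamma^*}$ in powers of $x$, we get $\nabla(x^{\gamma'}h)(a)\ne0$ for some $\gamma'$. This value is $H_{\gamma'}(a)$.

(c) In the situation of (b), the zero scheme is geometrically reduced at $a$, since $F$-pure rings are reduced. It therefore has a smooth geometric point of codimension $r$. So some $r\times r$ minor of $(\partial_jf_i)$ is a non-zero polynomial.
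\end{Emp}

\begin{Prop}\label{P:rel}
Assume that $\Delta:=\det(\partial_jf_i)_{i,j\le r}$ and $H_\gamma$ are non-zero. Then
\begin{equation}\label{Eq:rel}
H_\gamma=(-1)^rx^\gamma\prod_{k=0}^{p-2}\bigl(f_1\cdots f_r\cdot J_{u^{(\gamma,k)}}\bigr),
\end{equation}
where each $u^{(\gamma,k)}$ has the form $(f_1,\ldots,f_r,P_{r+1}/\Delta^{j_{r+1}},\ldots,P_n/\Delta^{j_n})$. Here $0\le j_i<2np$, and the polynomials $P_i$ and $\Delta^{j_i}$ have degree at most $D$.
\end{Prop}

\begin{proof}
The functions $(y_1,\ldots,y_n):=(f_1,\ldots,f_r,x_{r+1},\ldots,x_n)$ are \'etale coordinates on $\{\Delta\ne0\}$, and $dy=\Delta\,dx$. Let $\xi_i:=\partial/\partial y_i$ and $\nabla_y:=\prod_i\xi_i^{p-1}$. Over an algebraic closure of $F$, the Cartier operator sends $g\,dx$ to $((-1)^n\nabla g)^{1/p}dx$. It does not depend on the coordinates (see \cite[\S7]{Kz}). Therefore
\[
\nabla(\Delta G)=\Delta^p\,\nabla_y(G)
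\]
for every rational function $G$.

Take $G=b\prod_{i\le r}(y_i-c_i)^{p-1}$, where $b:=x^\gamma/\Delta$ and the $c_i$ are constants, and evaluate at a point with $\Delta\ne0$ and $f_i=c_i$. Only the term in which each $\xi_i^{p-1}$, $i\le r$, is applied to $(y_i-c_i)^{p-1}$ survives. Hence
\[
H_\gamma=(-1)^r\Delta^p\,\xi_{r+1}^{p-1}\cdots\xi_n^{p-1}(b).
\]

We apply Proposition \ref{P:product} to $\xi_{r+1},\ldots,\xi_n$ and $b$, and set $u^{(\gamma,k)}:=(f_1,\ldots,f_r,u_{r+1,k},\ldots,u_{n,k})$. The $k$-th determinant, multiplied by $\Delta$, equals $f_1\cdots f_rJ_{u^{(\gamma,k)}}$. Since $\Delta^pb=\Delta^{p-1}x^\gamma$, this gives \eqref{Eq:rel}.

By Cramer's rule, $\Delta\xi_i$ is a vector field with polynomial coefficients of degree at most $rd$. So $\xi_i(P/\Delta^j)=P'/\Delta^{j+2}$ with $\deg P'\le\deg P+2rd$. We start from $x^\gamma/\Delta$ and differentiate at most $(n-r)(p-1)$ times. Since $r(n-r)\le n^2/4$, the stated bounds follow.
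\end{proof}

\section{Integrals of log-bounded functions}

In this section we prove the following result.

\subsection{Statement and sublevel estimates}

\begin{Thm}\label{T:int}
Let $S\subset F^n$ be a bounded basic set, let $f,g\in F[x]$ be non-zero, and let $c>0$ be rational. Assume that $|g||f|^{-c}$ is log-bounded on $S$. Then there exist a quasi-polynomial $Q$ of degree at most $n-1$ and $\delta>0$ such that
\[
A_m:=\int_{S\cap\{v(f)=m\}}\chi(\ac f)\,|g|\,|f|^{-c}\,dx=Q(m)+O(q^{-\delta m})\qquad(m\to\infty).
\]
\end{Thm}

The proof is given in \ref{E:pfint}. We begin with a standard estimate. For a Laurent polynomial $P$ over $F$, we denote by $v_0(P)$ the minimum of the valuations of its coefficients.

\begin{Lem}\label{L:remez}
Let $P\in F[x]$ be non-zero of degree at most $D$, where $D\ge1$. For every real $N>0$ we have
\[
\vol\{x\in\cO^n\mid v(P(x))\ge v_0(P)+N\}\le nD\,q^{-N/(nD)}.
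\]
\end{Lem}

\begin{proof}
We may assume that $v_0(P)=0$. For $n=1$ we have $|P(x)|=\prod|x-\rho|$ on $\cO$, where $\rho$ runs over the roots of absolute value at most one. So our set is covered by at most $D$ sets of diameter at most $q^{-N/D}$.

For $n>1$, view $P$ as a polynomial in $x_n$, and choose a coefficient $P'$ with $v_0(P')=0$. By induction, the set where $v(P')\ge N(n-1)/n$ has volume at most $(n-1)Dq^{-N/(nD)}$. Over its complement, apply the case $n=1$ with $N/n$ in place of $N$.
\end{proof}

\begin{Emp}\label{E:theta}
{\bf Logarithmic derivatives.}
(a) Let $\theta:=t\,d/dt$. It is a derivation of $F$ satisfying $v(\theta y)\ge v(y)$. For $y\in(F^\times)^n$ we set $\vartheta(y):=(\theta y_i/y_i)_i\in\cO^n$. Note that $\vartheta(t^ay)=\vartheta(y)+a$ for $a\in\ZZ^n$, where $t^ay:=(t^{a_i}y_i)_i$.

(b) Let $F[Y^{\pm1},Z]$ be the ring of polynomials in $Y_1^{\pm1},\ldots,Y_n^{\pm1},Z_1,\ldots,Z_n$. For $P=\sum_eY^eP_e(Z)$ in this ring, we set
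\[
P[y]:=P(y,\vartheta(y)),\qquad v_a(P):=\min_e\bigl(v_0(P_e)+\lan a,e\ran\bigr).
\]
If $v(y):=(v(y_i))_i$ equals $a$, then $v(P[y])\ge v_a(P)$.

(c) We equip $(F^\times)^n$ with the Haar measure $d^\times y:=\prod_idy_i/|y_i|$.
\end{Emp}

\begin{Lem}\label{L:remez2}
For every non-zero $P\in F[Y^{\pm1},Z]$ there exist $C,\delta>0$ such that for all $a\in\ZZ^n$ and $N>0$ the set
\[
\{y\mid v(y)=a,\ v(P[y])\ge v_a(P)+N\}
\]
has measure at most $Cq^{-\delta N}$.
\end{Lem}

\begin{proof}
The polynomials $P^a:=P(t^aY,Z+a)$ lie in a fixed finite-dimensional space $W$. They satisfy $v_0(P^a)=v_a(P)$ and $P[t^ay]=P^a[y]$. So it suffices to prove the estimate for $a=0$, uniformly for all non-zero elements of $W$.

Write $y_i=\sum_{j=0}^{p-1}t^js_{ij}^p$. The map $s\mapsto y$ is an isomorphism of compact groups $\cO^{np}\to\cO^n$, hence preserves the measure. We have $\theta y_i=\sum_jj\,t^js_{ij}^p$. The $2n$ polynomials $y_i,\theta y_i$ are linearly independent linear forms in the $s_{ij}^p$, so they are algebraically independent over $F$.

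Therefore, for large $l$, the rule $P'\mapsto(y_1\cdots y_n)^lP'[y]$ defines an injective $F$-linear map $W\to F[s]$. All norms on $W$ are equivalent, so this map changes $v_0$ by a bounded amount. Since the $y_i$ are units on our set, the assertion follows from Lemma \ref{L:remez}.
\end{proof}

\subsection{Asymptotically periodic functions}

\begin{Emp}
{\bf Notation.}
(a) We write elements of $\RR^{n+1}$ as $z=(a,m)$, with $a\in\RR^n$ and $m=m(z)\in\RR$. We denote the maximum norm by $\|\cdot\|$. For $\zeta\in\RR^{n+1}$, let $V_\zeta$ be the smallest subspace which is defined over $\QQ$ and contains $\zeta$.

(b) Let $\cR\subset\CC[[T]]$ be the space of series which define meromorphic functions on a disc of radius greater than one, with poles only at roots of unity. Equivalently, the $m$-th coefficient is a quasi-polynomial in $m$ up to an exponentially small error.
\end{Emp}

\begin{Def}\label{D:per}
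A function $I:\ZZ^{n+1}\to\CC$ is {\em asymptotically periodic}, if for every $\zeta\in\RR^{n+1}$ with $m(\zeta)>0$ there exist $b\in\ZZ^{n+1}\cap V_\zeta$ with $m(b)>0$, an open cone $U_\zeta\ni\zeta$, and $C,\delta>0$ such that
\[
|I(z+b)-I(z)|\le Cq^{-\delta\|z\|}\qquad\text{for all }z\in U_\zeta\cap\ZZ^{n+1}.
\]
\end{Def}

\begin{Lem}\label{L:per}
Let $I$ be asymptotically periodic and supported on the cone $\{\|a\|\le Am\}$ for some $A>0$. Then $\sum_zI(z)T^{m(z)}\in\cR$.
\end{Lem}

\begin{proof}
Call $\Pi\subset\ZZ^{n+1}$ {\em polyhedral}, if it is given by finitely many inequalities $\lambda_i(z)\ge c_i$, with integral linear forms $\lambda_i$ and integers $c_i$. Set $\Sigma_\Pi:=\sum_{z\in\Pi}I(z)T^{m(z)}$. Suppose that $\Pi\subset z_0+V$, where $z_0\in\ZZ^{n+1}$ and $V$ is a subspace defined over $\QQ$. We show that $\Sigma_\Pi\in\cR$ by induction on $\dim V$. The case $V=0$ is clear.

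For $\zeta\ne0$ with $m(\zeta)\le0$, let $U_\zeta$ be the complement of the cone $\{\|a\|\le Am\}$. The unit sphere of $V$ is compact. So we can cut $V\setminus\{0\}$ by finitely many rational hyperplanes into cells, such that the closure of each cell in $V\setminus\{0\}$ lies in some $U_\zeta$ with $\zeta\in V$. Translating the cells by $z_0$, we decompose $\Pi\setminus\{z_0\}$ into polyhedral sets. Thus we may assume that all but finitely many points of $\Pi$ lie in one such $U_\zeta$.

If $m(\zeta)\le0$, then $\Sigma_\Pi$ is a polynomial. Otherwise, let $b\in V_\zeta\subset V$ be as in Definition \ref{D:per}. The series
\[
\Sigma_{\Pi+b}-T^{m(b)}\Sigma_\Pi=\sum_{z\in\Pi}\bigl(I(z+b)-I(z)\bigr)T^{m(z+b)}
\]
converges for $|T|<q^\delta$. Since $\cR$ is stable under division by $1-T^{m(b)}$, it remains to show that $\Sigma_\Pi-\Sigma_{\Pi+b}\in\cR$.

The set $\Pi\setminus(\Pi+b)$ is the disjoint union of the finitely many polyhedral sets
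\[
\{z\in\Pi\mid\lambda_j(z)\ge c_j+\lambda_j(b)\text{ for }j<i,\ \lambda_i(z)=c'\},\qquad c_i\le c'<c_i+\lambda_i(b).
\]
An index $i$ occurs here only if $\lambda_i(b)\ne0$, and then $V\cap\ker\lambda_i\ne V$. So the induction hypothesis applies to each of these sets. The set $(\Pi+b)\setminus\Pi$ is treated in the same way.
\end{proof}

\subsection{Generic points of a torus}

\begin{Emp}\label{E:ultra}
{\bf Set-up.}
(a) Fix an ultrafilter on an index set, and positive real numbers $\rho_j$ which tend to infinity along it. Let $\wF\supset F$ be the corresponding ultrapower. For $h=(h_j)\in\wF$ we set
\[
w(h):=\lim_jv(h_j)/\rho_j\in\RR\cup\{\pm\infty\}.
\]
Then $\cV:=\{w\ge0\}$ is a valuation ring with maximal ideal $\fm_\cV=\{w>0\}$. It contains the ultrapower of $\cO$, which is henselian. Hence $\cV$ is henselian as well (see \cite[Chapters 4 and 5]{EP} for the facts on henselian fields used below). We have $w(F^\times)=0$. The derivation $\theta$ acts on $\wF$, and $w(\theta h)\ge w(h)$.

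(b) Let $\alpha\in\RR^n$. We call $y\in(\wF^\times)^n$ {\em $\alpha$-generic}, if for every non-zero $P=\sum_eY^eP_e(Z)$ we have
\[
w(P[y])=\min\{\lan\alpha,e\ran\mid P_e\ne0\}.
\]
In this case $t^\beta y$ is $\alpha$-generic for every $\beta\in\ZZ^n$.

(c) Fix an $\alpha$-generic $y$, and set $E:=F(y)\subset\wF$. It is a rational function field, on which $w$ is a monomial valuation, trivial on $F$. Its value group is $\Gamma=\{\lan\alpha,e\ran\mid e\in\ZZ^n\}$. Let $e_1,\ldots,e_s$ be a basis of the saturated lattice $\alpha^\perp\subset\ZZ^n$. The residue field $\kappa$ of $E$ is purely transcendental over $F$, generated by the residues of the $y^{e_i}$. Moreover, the residues of $\vartheta_1(y),\ldots,\vartheta_n(y)$ are algebraically independent over $\kappa$. The function $w$ is a real valuation on every algebraic extension of $E$ inside $\wF$.

(d) Let $E^h\subset\wF$ be the henselization of $E$. Let $L\subset\wF$ be a finite extension of $E^h$, with value group $\Gamma_L$ and residue field $\kappa_L$.

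The generalized stability theorem \cite[Theorem 1.1]{Ku} states that a valued function field without transcendence defect over a defectless field is defectless. Its henselization is then defectless too. The theorem applies to $E$ over the trivially valued field $F$, because $\operatorname{rank}\Gamma+\operatorname{tr.deg}(\kappa/F)=n$. Therefore
\begin{equation}\label{Eq:defectless}
[L:E^h]=[\Gamma_L:\Gamma]\,[\kappa_L:\kappa].
\end{equation}
\end{Emp}

\begin{Lem}\label{L:tame}
The extension $\kappa_L/\kappa$ is separable, and $[\Gamma_L:\Gamma]$ is prime to $p$.
\end{Lem}

\begin{proof}
{\bf Step 1.} Consider a finite sum $G=\sum_\lambda G_\lambda$, where
\[
G_\lambda=h_\lambda^p\,t^{\lambda_0}y_1^{\lambda_1}\cdots y_n^{\lambda_n},\qquad h_\lambda\in L^\times,
\]
and the exponents $\lambda\in\ZZ^{n+1}$ are distinct modulo $p$. We claim that $w(G)=\min_\lambda w(G_\lambda)$.

Take a counterexample with the smallest number of terms. It has at least two terms, and they all have the same value. Dividing by one of them, we may assume that this value is zero and that $\lambda=0$ occurs. Then $w(\theta G)\ge w(G)>0$, and
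\[
\theta G=\sum_\lambda\lambda_0G_\lambda+\sum_{i=1}^n\vartheta_i(y)\sum_\lambda\lambda_iG_\lambda.
\]
The residues of the $\vartheta_i(y)$ are algebraically independent over $\kappa$, hence over $\kappa_L$. Therefore $w(\sum_\lambda\lambda_iG_\lambda)>0$ for every $i=0,\ldots,n$.

Choose $i$ such that $\lambda_i\not\equiv0\pmod p$ for some occurring $\lambda$. Elements of $\FF_p$ are $p$-th powers, so $\sum_\lambda\lambda_iG_\lambda$ is again a counterexample. It has fewer terms, because the term with $\lambda=0$ has disappeared. This contradiction proves the claim.

{\bf Step 2.} The vectors $e_1,\ldots,e_s$ are linearly independent modulo $p$. So, by Step 1, the residues of $t,y^{e_1},\ldots,y^{e_s}$ are $p$-independent in $\kappa_L$. Since $\kappa_L/\kappa$ is finite, we have $[\kappa_L:\kappa_L^p]=[\kappa:\kappa^p]=p^{s+1}$. Thus these residues form a $p$-basis of $\kappa_L$. In particular $\kappa_L=\kappa_L^p\kappa$, so $\kappa_L/\kappa$ is separable.

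{\bf Step 3.} Assume that $p$ divides $[\Gamma_L:\Gamma]$. Then there exist $h\in L^\times$ and $e\in\ZZ^n$ with $w(h)\notin\Gamma$ and $pw(h)=\lan\alpha,e\ran$. Hence $e\notin p\ZZ^n+\alpha^\perp$. Expanding the residue of $y^e/h^p$ in the $p$-basis of Step 2, we get
\[
w\Bigl(y^e-\sum h_{i,e'}^p\,t^iy^{e'}\Bigr)>w(y^e),
\]
where $e'\in\alpha^\perp$ and the pairs $(i,e')$ are distinct modulo $p$. This contradicts Step 1.
\end{proof}

\begin{Emp}\label{E:ell}
{\bf Translations.} Let $M$ be a multiple of $[L:E^h]$. Let $\beta\in M\ZZ^n$ be such that $\lan\beta,e\ran=0$ for all $e\in\alpha^\perp$. Then the rule $\lan\alpha,e\ran\mapsto\lan\beta,e\ran$ defines a $\QQ$-linear map $\ell:\QQ\Gamma\to\QQ$. Since $M\Gamma_L\subset\Gamma$, we have $\ell(\Gamma_L)\subset\ZZ$.
\end{Emp}

\begin{Lem}\label{L:sigma}
There exists an $F$-embedding $\sigma:L\to L$ such that $\sigma(y)=t^\beta y$ and
\begin{equation}\label{Eq:sigma}
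\sigma(h)\in t^{\ell(w(h))}\,h\,(1+\fm_\cV)\qquad\text{for all }h\in L^\times.
\end{equation}
\end{Lem}

\begin{proof}
The substitution $y\mapsto t^\beta y$ is an automorphism $\sigma$ of $E$. It preserves $w$ and acts trivially on $\kappa$, so it extends to $E^h$. Let $L_0\subset L$ be the maximal unramified subextension. By Lemma \ref{L:tame}, its residue field is $\kappa_L$. By Hensel's lemma, $\sigma$ extends to an automorphism of $L_0$ which is trivial on $\kappa_L$. Every element of $L_0^\times$ is a monomial in $y$ times a unit, so \eqref{Eq:sigma} holds on $L_0$.

Choose a basis $\omega_1,\ldots,\omega_l$ of $\Gamma_L$ and integers $n_i\ge1$ such that the $n_i\omega_i$ form a basis of $\Gamma$. The $n_i$ are prime to $p$, by Lemma \ref{L:tame}. So every element of $L\cap(1+\fm_\cV)$ has an $n_i$-th root in this group, and similarly for $L_0$. Since $L$ and $L_0$ have the same residue field, we can therefore find $\pi_i\in L$ with $w(\pi_i)=\omega_i$ and $c_i:=\pi_i^{n_i}\in L_0$.

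The monomials $\pi^j$ with $0\le j_i<n_i$ have distinct values modulo $\Gamma$. By \eqref{Eq:defectless}, they form a basis of $L$ over $L_0$. Thus $L$ is generated over $L_0$ by the $\pi_i$, with the only relations $\pi_i^{n_i}=c_i$.

By \eqref{Eq:sigma} for $L_0$, we can write $\sigma(c_i)=c_i(t^{\ell(\omega_i)}\epsilon_i)^{n_i}$ with $\epsilon_i\in L_0\cap(1+\fm_\cV)$. So $\sigma$ extends to $L$ by $\sigma(\pi_i):=t^{\ell(\omega_i)}\epsilon_i\pi_i$. This extension preserves $w$, because $L_0$ is henselian. Finally, $L^\times$ is generated by $L_0^\times$, the $\pi_i$ and $L\cap(1+\fm_\cV)$, and \eqref{Eq:sigma} holds for each of these.
\end{proof}

\subsection{Coverings of a torus}

\begin{Emp}\label{E:cover}
{\bf Set-up.}
(a) Fix $u\in(K^\times)^n$ with $J_u\ne0$, elements $f,h_0,\ldots,h_l\in K^\times$, and a real number $\eta>0$. Set $d_u:=[K:F(u)]$ and $M:=d_u!$. Choose non-empty open subschemes $X\subset\mathbb A^n_F$ and $X'\subset\mathbb G_{m,F}^n$ such that $u:X\to X'$ is finite \'etale, and $f,h_0,\ldots,h_l$ are invertible on $X$.

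(b) For $x\in X(F)$ we set $\Psi(x):=\chi(\ac f(x))|h_0(x)|^\eta$ if $v(h_i(x))\ge0$ for all $i=0,\ldots,l$, and $\Psi(x):=0$ otherwise. For $y\in(F^\times)^n$ and $(a,m)\in\ZZ^{n+1}$ we set
\[
\Sigma(y,m):=\sum_{x\in X(F),\ u(x)=y,\ v(f(x))=m}\Psi(x),\qquad I(a,m):=\int_{v(y)=a}\Sigma(y,m)\,d^\times y.
\]

(c) Since $|\Psi|\le1$, we have $\sum_m|\Sigma(y,m)|\le d_u$ and $\sum_m|I(a,m)|\le d_u$. By the change of variables formula, $I(a,m)$ is the integral of $\Psi|J_u|\,dx$ over the set $\{v(u)=a,\ v(f)=m\}$.
\end{Emp}

\begin{Lem}\label{L:bij}
Let $y$ be $\alpha$-generic, and let $\beta\in M\ZZ^n$ be orthogonal to $\alpha^\perp$. Then there is a bijection $x\mapsto x'$ between the fibers of $X(\wF)$ over $y$ and over $t^\beta y$, such that for every invertible function $h$ on $X$ we have $w(h(x))\in M^{-1}\Gamma$ and
\begin{equation}\label{Eq:bij}
h(x')\in t^{\ell(w(h(x)))}\,h(x)\,(1+\fm_\cV).
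\end{equation}
\end{Lem}

\begin{proof}
The fiber over $y$ is the set of $F$-embeddings $K\to\wF$ sending $u$ to $y$. Let $L$ be the field generated over $E^h$ by their images. It lies in a splitting field of a polynomial of degree $d_u$, so $[L:E^h]$ divides $M$.

Composition with the map $\sigma$ of Lemma \ref{L:sigma} is an injection into the fiber over $t^\beta y$, and it satisfies \eqref{Eq:bij}. The same argument for the $\alpha$-generic point $t^\beta y$ and the vector $-\beta$ gives an injection in the opposite direction. Both fibers are finite, so our map is a bijection.
\end{proof}

\begin{Prop}\label{P:per}
The function $I$ is asymptotically periodic.
\end{Prop}

\begin{proof}
Let $\zeta=(\alpha,\mu)$ with $\mu>0$. We may assume that $\|\zeta\|=1$. Rational points are dense in $V_\zeta$, so we can choose $b=(\beta,\nu)\in M\ZZ^{n+1}\cap V_\zeta$ with $\nu>0$. Every rational linear form which vanishes on $\zeta$ also vanishes on $b$. In particular, $\beta$ is orthogonal to $\alpha^\perp$, and
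\begin{equation}\label{Eq:nu}
\mu\in\QQ\Gamma\quad\Longrightarrow\quad\ell(\mu)=\nu.
\end{equation}

{\bf Step 1.} Let $\cP$ be a finite set of non-zero elements of $F[Y^{\pm1},Z]$, and let $k\ge1$ be an integer. We call a pair consisting of $z=(a,m)\in\ZZ^{n+1}$ and $y\in(F^\times)^n$ {\em $(\cP,k)$-admissible}, if
\[
\|z\|\ge k,\quad\Bigl\|\frac z{\|z\|}-\zeta\Bigr\|<\frac1k,\quad v(y)=a,\quad v(P[y])<v_a(P)+\frac{\|z\|}k\ \text{ for all }P\in\cP.
\]
It suffices to find $(\cP,k)$ such that every admissible pair satisfies
\begin{equation}\label{Eq:adm}
|\Sigma(t^\beta y,m+\nu)-\Sigma(y,m)|\le q^{-\|z\|/k}.
\end{equation}

Indeed, $I(z+b)-I(z)$ is the integral over $\{v(y)=a\}$ of the difference appearing in \eqref{Eq:adm}, and this difference is bounded by $2d_u$. The second condition of admissibility defines an open cone containing $\zeta$, while the first one excludes only finitely many $z$. By Lemma \ref{L:remez2}, the last condition fails on a set of measure $O(q^{-\delta\|z\|/k})$.

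{\bf Step 2.} Assume that no such $(\cP,k)$ exists. For every index $j=(\cP,k)$ choose an admissible pair $(z_j,y_j)$, with $z_j=(a_j,m_j)$, which violates \eqref{Eq:adm}. The indices form a directed set. Choose an ultrafilter on it which contains all the sets $\{j'\ge j\}$, and apply \ref{E:ultra} with $\rho_j:=\|z_j\|$.

Then $a_j/\rho_j\to\alpha$ and $m_j/\rho_j\to\mu$. By the last condition of admissibility and \ref{E:theta}(b), the point $y=(y_j)$ is $\alpha$-generic. The fibers of $X(\wF)$ over $y$ and $t^\beta y$ are the ultraproducts of the fibers of $X(F)$ over $y_j$ and $t^\beta y_j$, and the latter have at most $d_u$ elements. Hence Lemma \ref{L:bij} gives, for almost all $j$, a bijection $x_j\mapsto x'_j$ between these two fibers.

{\bf Step 3.} Fix a point $x=(x_j)$ over $y$. We compare the contribution of $x_j$ to $\Sigma(y_j,m_j)$ with that of $x'_j$ to $\Sigma(t^\beta y_j,m_j+\nu)$, using \eqref{Eq:bij}. Each assertion below holds for almost all $j$.

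$\bullet$ If $w(f(x))\ne\mu$, then both contributions vanish. Otherwise $\mu\in\QQ\Gamma$, and \eqref{Eq:nu} gives $v(f(x'_j))=v(f(x_j))+\nu$.

$\bullet$ We have $\chi(\ac f(x'_j))=\chi(\ac f(x_j))$, because $\chi$ is trivial near $1$.

$\bullet$ If $w(h_i(x))=0$, then $v(h_i(x'_j))=v(h_i(x_j))$. Otherwise both of these numbers have the sign of $w(h_i(x))$.

Thus the two contributions are equal unless $w(h_0(x))>0$. In that case both have absolute value at most $q^{-\epsilon\rho_j}$, for some $\epsilon>0$ independent of $j$.

There are finitely many $x$. So the left-hand side of \eqref{Eq:adm} is at most $2d_uq^{-\epsilon\rho_j}$ for some $\epsilon>0$ and almost all $j$. Since $k$ and $\rho_j$ tend to infinity along the ultrafilter, this contradicts the choice of $(z_j,y_j)$.
\end{proof}

\begin{Emp}\label{E:pfint}
\begin{proof}[Proof of Theorem \ref{T:int}]
Multiplying $f$ by a power of $t$, we may assume that $v(f)\ge1$ on $S$. Next we decompose $S$ into basic sets, according to the first of the given functions $|J_u|$ which is maximal. Thus we may assume that $|g||f|^{-c}\le C|J_u|$ on $S$ for a single $u$ with $J_u\ne0$.

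Choose an integer $N\ge1$ with $Nc\in\ZZ$, and set $h_0:=t^{N'}g^Nf^{-Nc}J_u^{-N}$. For large $N'$ we have $v(h_0)\ge0$ on $S$, and
\[
|g||f|^{-c}=q^{N'/N}|h_0|^{1/N}|J_u|.
\]

Write each $u_i$ as a quotient of polynomials. Their valuations are bounded below on $S$. So Lemma \ref{L:remez}, applied after rescaling $x$, shows that for a sufficiently large integer $A$ the set $\{x\in S\mid\|v(u(x))\|>Am\}$ has volume $O(q^{-(c+1)m})$. Its contribution to $A_m$ is therefore $O(q^{-m})$. Hence we may add the inequalities $v(f^Au_i^{\pm1})\ge0$ to the definition of $S$.

Now apply \ref{E:cover}, with $\eta=1/N$ and with $h_1,\ldots,h_l$ the functions defining $S$. Then $A_m=q^{N'/N}\sum_aI(a,m)$, and $I$ is supported on $\{\|a\|\le Am\}$. By Proposition \ref{P:per} and Lemma \ref{L:per}, we have $A_m=Q(m)+O(q^{-\delta m})$ for a quasi-polynomial $Q$.

Finally, \ref{E:cover}(c) gives $\sum_{m'\le m}|A_{m'}|\le q^{N'/N}d_u(2Am+1)^n$. Therefore $\deg Q\le n-1$.
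\end{proof}
\end{Emp}

\section{Proofs of the main results}

\subsection{The zeta function}

\begin{Emp}
\begin{proof}[Proof of Theorem \ref{T:A}]
We may assume that $\phi$ is the characteristic function of a ball $S$ contained in the original support. In case (b), we may assume that $g\neq0$, and then $|g||f|^{-c}$ is log-bounded on $S$ by Theorem \ref{T:dom}. In case (a) we set $g:=1$. By \ref{E:test}(b),(c), the ideal $\tau_c$ has no zero on the compact set $S$. So $|\tau_c|$ is bounded below on $S$, and $|f|^{-c}$ is again log-bounded.

In the notation of Theorem \ref{T:int}, the zeta function equals $\sum_mA_mT^m$ with $T=q^{-(s+c)}$. Let $M$ be a period of $Q$. Since $\deg Q\le n-1$, the series $(1-T^M)^n\sum_{m\ge0}Q(m)T^m$ is a polynomial. The remaining part of $\sum_mA_mT^m$ converges for $0<|T|<q^\delta$, that is, for $\operatorname{Re}s>-c-\delta$.
\end{proof}
\end{Emp}

\subsection{Points modulo $t^m$}

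We use the notation of \ref{E:rel}, and set
\[
S_m:=\{x\in\cO^n\mid v(f_i(x))\ge m\text{ for all }i\}.
\]
Thus $N_m=q^{mn}\vol(S_m)$.

\begin{Prop}\label{P:vol}
Assume that some $r\times r$ minor of $(\partial_jf_i)$ is non-zero. Let $m\ge1$ and $0<\epsilon\le1$ be such that $\max_\gamma|H_\gamma|\ge\epsilon$ on $S_m$. Then

(a) the function $|f_1\cdots f_r|^{-1}$ is log-bounded on $S_m$;

(b) $\vol(S_m)\le\epsilon^{-1}D^{5n}m^{n-r}q^{-rm}$.
\end{Prop}

\begin{proof}
After renumbering the variables, Proposition \ref{P:rel} applies. By \eqref{Eq:rel}, the set $S_m$ is covered by at most $p^{n+1}$ subsets, on each of which
\begin{equation}\label{Eq:jac}
|f_1\cdots f_r\cdot J_u|\ge\epsilon^{1/(p-1)}\ge\epsilon
\end{equation}
for one of the tuples $u=u^{(\gamma,k)}$. This proves (a).

To prove (b), fix one such subset, and write $u_i=P_i/\Delta^{j_i}$ for $i>r$. Set $N:=nDrm$. Remove the points at which $v(P(x))\ge v_0(P)+N$ for one of the polynomials $P=\Delta,P_{r+1},\ldots,P_n$. By Lemma \ref{L:remez}, the removed set has volume at most $n^2Dq^{-rm}\le D^2q^{-rm}$.

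On the remaining set $S'$, each $v(u_i)$ with $i>r$ takes at most $(j_i+1)N\le D^3m$ values. So the image of $S'$ under $u$ has volume at most $q^{-rm}(D^3m)^{n-r}$ for the measure $\prod_{i\le r}dy_i\prod_{i>r}d^\times y_i$. The pullback of this measure is $|f_1\cdots f_rJ_u|\,dx$.

The map $u$ is \'etale at the points of $S'$. So the points of $S'$ over a given $y$ are isolated solutions of the equations $f_i=y_i$ for $i\le r$ and $P_i=y_i\Delta^{j_i}$ for $i>r$. These equations have degree at most $D$. By B\'ezout's theorem, there are at most $D^n$ such points. Using \eqref{Eq:jac}, we get
\[
\vol(S')\le\epsilon^{-1}D^n(D^3m)^{n-r}q^{-rm}\le\epsilon^{-1}D^{4n-3}m^{n-r}q^{-rm}.
\]
Since $p^{n+1}(D^2+D^{4n-3})\le D^{5n}$, the assertion follows.
\end{proof}

\begin{Emp}
\begin{proof}[Proof of Theorem \ref{T:C}]
If the reductions have no common zero in $\FF_q^n$, then $N_m=0$. Otherwise, \ref{E:rel}(b),(c) for $k=\FF_q$ show that the assumptions of Proposition \ref{P:vol} hold for every $m\ge1$ with $\epsilon=1$.
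\end{proof}
\end{Emp}

\begin{Emp}
\begin{proof}[Proof of Theorem \ref{T:B}]
The compact sets $S_m$ decrease to the set of common zeros in $\cO^n$. If this set is empty, then $N_m=0$ for large $m$. Otherwise, by \ref{E:rel}(b),(c) for $k=F$ and compactness, there exist $m_0$ and $\epsilon$ such that the assumptions of Proposition \ref{P:vol} hold for all $m\ge m_0$.

Decompose $S_{m_0}$ into basic sets, according to the first index $i$ for which $v(f_i)$ is minimal. On the $i$-th set we have $|f_i|^{-r}\le|f_1\cdots f_r|^{-1}$, so $|f_i|^{-r}$ is log-bounded there. Theorem \ref{T:int}, applied with $f=f_i$, $g=1$, $\chi=1$ and $c=r$, gives
\[
\vol(S_m\setminus S_{m+1})=q^{-rm}\bigl(Q_0(m)+O(q^{-\delta m})\bigr)
\]
for a quasi-polynomial $Q_0$. Summing these volumes, we obtain the required formula with the quasi-polynomial $Q(m):=\sum_{j\ge0}q^{-rj}Q_0(m+j)$. Its degree is at most $n-r$, by Proposition \ref{P:vol}(b).
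\end{proof}
\end{Emp}

Since Theorem \ref{T:C} is uniform in $q$, it has a geometric consequence. The dimensions of jet schemes in positive characteristic are governed by log canonical thresholds (see \cite{Zh}); the point here is the bound on the number of components.

\begin{Cor}
Let $X\subset\mathbb A^n$ be an $F$-pure complete intersection over $\overline{\FF}_p$, given by $r$ equations of degree at most $d$. Then the jet scheme $\operatorname{Hom}(\operatorname{Spec}\overline{\FF}_p[t]/t^m,X)$ has pure dimension $m(n-r)$, and it has at most $(2n^2pd)^{5n}m^{n-r}$ irreducible components.
\end{Cor}

\begin{proof}
The jet scheme is given by $mr$ equations in $mn$ variables, so its components have dimension at least $m(n-r)$. Apply Theorem \ref{T:C} over larger and larger finite fields over which the equations and all the components are defined. Both assertions now follow from the Lang--Weil estimate.
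\end{proof}

\end{document}
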